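\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Amp}{\mathcal{A}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\title{Bounds on the Diameter of Principal Congruence Shimura Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

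\begin{abstract}
We prove that the principal congruence cover of prime level $q$ of a compact Shimura curve over $\Q$ has diameter at most $(\frac53+o(1))\log g$, where $g$ is its genus. The previous constant was $2$, which is also what the spectral gap gives under Selberg's eigenvalue conjecture. Equivalently, every element of $\SL_2(\Z/q\Z)$ lifts to a unit of size $O(q^{5/2+\vep})$ in a maximal order of the quaternion algebra. The proof is unconditional.
\end{abstract}

\section{Introduction}

The diameter is one of the simplest measures of how well a surface is connected. A closed hyperbolic surface of genus $g$ has diameter at least $\log g$, and random constructions attain this asymptotically \cite{BCP}. The standard explicit examples of well connected surfaces are congruence surfaces. For these one asks for the least $c$ such that
\[
\diam\le (c+o(1))\log g .
\]

Let $\OO$ be a maximal order in an indefinite quaternion division algebra over $\Q$ of discriminant $\dd$, and let $\Gamma\subset\SL_2(\R)$ be its group of units of norm one. For a prime $q\nmid2\dd$, reduction maps $\Gamma$ onto $\SL_2(\Z/q\Z)$, with kernel $\Gamma(q)$. The compact surface $S_q=\Gamma(q)\backslash\HH$ has genus $g\asymp q^3$. Its diameter measures the worst case of strong approximation: the constant $c$ is admissible exactly when every element of $\SL_2(\Z/q\Z)$ has a lift to $\Gamma$ of size $q^{3c/2+o(1)}$.

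For $\SL_2(\Z)$ the lifting problem is solved. Sarnak \cite{Sarnak} showed that size $q^{2+\vep}$ always suffices. Kamber and Varj\'u \cite{KV} proved that the exponent $2$ is sharp for all $q$, and extended both statements to $\SL_n(\Z)$. These lifts are built one row at a time, which cannot be done in a division algebra. There, the density theorem of Sarnak and Xue \cite{SX} gives lifts of size $q^{3/2+\vep}$ for almost all elements, see \cite{GK}. Multiplying two of them gives $q^{3+\vep}$ for all elements, that is, $c=2$. The usual spectral gap argument gives nothing better, even under Selberg's conjecture.

The same constant occurs in related problems. Steiner \cite{Steiner} obtained diameter bounds of this strength for Eichler orders. For quadratic forms in four variables and for the Lubotzky--Phillips--Sarnak graphs, Sardari \cite{Sardari} reached the constant $2$ by the circle method and conjectured that $\frac43$ is the truth. We prove the following.

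\begin{theorem}\label{thm:main}
Let $\vep>0$. For all primes $q\nmid 2\dd$,
\[
4\log q-O(1)\le \diam S_q\le(5+\vep)\log q+O_\vep(1).
\]
In particular $\diam S_q\le(\frac53+o(1))\log g$, and every element of $\SL_2(\Z/q\Z)$ has a lift $\gamma\in\Gamma$ with $\|\gamma\|\ll_\vep q^{5/2+\vep}$.
\end{theorem}

The new statement is the upper bound. The lower bound comes from the repulsion argument of \cite{Sarnak,Sardari,KV}, and we do not close the gap between the two. Our constants are ineffective, since we quote Siegel's theorem.

We outline the proof. A smoothed count $\CC(z,w)$ of the geodesics of length at most $\log X$ joining two points of $S_q$ should have size $X/q^3$. It is the first Fourier coefficient of a theta function of level $\dd q^2$, whereas $S_q$ has volume $\asymp q^3$. Let $F$ be the difference of the theta functions of two nearby pairs of points. Expanding $F=\sum b_j\varphi_j+\dots$ in Maass forms, we bound the change in $\CC$ essentially by
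\[
X^{1/2}\Big(\|F\|^2+\sum_{\text{exceptional}}q^{2\theta_j}|b_j|^2\Big)^{1/2},\qquad X\approx q^5,
\]
where the exceptional eigenvalues are $\frac14-\theta_j^2$. We show that the expression in parentheses is about $1/q$.

There are two obstacles. First, a short lattice vector makes the theta function too large. We therefore move the pair of points along a path on which the length of this vector is constant, so that its terms cancel in $F$. Second, the exceptional forms carry the weights $q^{2\theta_j}$. We amplify them by averaging over a large disc, in the spirit of \cite{SX}. This leads to a count of pairs of quaternions with equal norms and very different sizes, which we estimate sharply. The idea of bounding the norm of a quaternionic theta function by counting pairs comes from Khayutin, Nelson and Steiner \cite{KNS}, and it was applied to diameters in \cite{Steiner}.

\section{Notation}\label{sec:notation}

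Put $e(x)=e^{2\pi ix}$. Let $d$ be the hyperbolic distance on $\HH$, and $d\mu=y^{-2}dx\,dy$. Implied constants may depend on $\OO$ and on two small fixed numbers $\vep,\eta>0$, and $q$ is assumed large. We write $A\lle B$ if $A\ll q^{C\vep}B$ for an absolute constant $C$.

Identify $\OO\otimes\R$ with $M_2(\R)$, so that the reduced norm $n(\alpha)=\alpha\bar\alpha$ is the determinant. Let $\|\cdot\|$ be the Frobenius norm and $\langle\alpha,\beta\rangle=\tr(\alpha\bar\beta)$. Orthogonality of quaternions, and the dual lattice $L^\sharp$, always refer to this pairing. An element of $\OO$ is \emph{primitive} if it lies in no $p\OO$.

The group $\GL_2(\R)$ acts on $\HH$ by isometries, with negative determinants acting antiholomorphically. For $z=g_zi$ and $w=g_wi$, with $g_z,g_w\in\SL_2(\R)$, define the Euclidean \emph{length} $|\alpha|=|\alpha|_{z,w}$ by
\[
|\alpha|^2=\tfrac12\|g_z^{-1}\alpha g_w\|^2 .
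\]
For invertible $\alpha$ this equals $|n(\alpha)|\cosh d(z,\alpha w)$. We have $|n(\alpha)|\le|\alpha|^2$, and the functional $\langle\alpha,\cdot\rangle$ has norm $2|\alpha|$. Moving $z$ or $w$ by a distance $s$ changes $|\alpha|^2$ by a factor of at most $e^s$. For every pair $(z,w)$ the lattice $\OO$ has covolume $\asymp1$, and its nonzero vectors have length at least $1$.

Our main object is the order
\[
\Lambda=\Z+q\OO .
\]
It has index $q^3$ in $\OO$, and its elements of norm one form $\Lambda^1=\pm\Gamma(q)$. Since we are in a division algebra,
\begin{equation}\label{eq:disc}
\tr(\delta)^2-4n(\delta)\ \text{ is a nonzero multiple of $q^2$ for all }\delta\in\Lambda\setminus\Z .
\end{equation}
Taking $\delta=\alpha\bar\beta$ gives
\begin{equation}\label{eq:repel}
|\alpha|^2|\beta|^2\ge q^2/8\qquad\text{for linearly independent }\alpha,\beta\in\Lambda .
\end{equation}

We use four standard facts.

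\medskip\noindent\textbf{(A)} Let a Euclidean lattice of rank $k\le4$ have successive minima $\lambda_1,\dots,\lambda_k$. Its covolume is $\asymp\prod\lambda_i$, and its dual has a nonzero vector of length $\ll1/\lambda_k$. It has a basis of lengths $\asymp\lambda_i$ in which the coordinates of any vector $v$ are $\ll|v|/\lambda_i$. So it has $\ll\prod(1+V/\lambda_i)$ vectors of length at most $V$. A symmetric convex body containing $k$ independent lattice points contains $\ll\text{volume}/\text{covolume}$ lattice points.

\medskip\noindent\textbf{(B)} A rational affine plane contains $O(W^\vep)$ elements of $\OO$ of given norm and of length at most $W$, where $W\ge 1$. Indeed, a line contains at most two. If there are three, the problem becomes an integral binary quadratic equation with nonsquare discriminant, whose coefficients and unknowns are $O(W^2)$. The divisor bound then applies.

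\medskip\noindent\textbf{(C)} If $(m,\dd)=1$, every element of $\SL_2(\Z/m\Z)$ has a lift to $\Gamma$ of size $\ll m^{O(1)}$. This follows from the spectral gap, see \cite[Theorem 1.1]{GN}. In particular $\diam S_q\ll\log q$.

We need one more consequence. Let $\delta\in\OO$ be primitive of norm $\ell$. Then $p^2\nmid\ell$ for $p\mid\dd$, and the left ideal $\OO\delta$ is determined by a point of $\mathbb P^1(\Z/\ell'\Z)$, where $\ell'$ is the part of $|\ell|$ prime to $\dd$. So for given $\ell$ there are $\ll|\ell|^{1+\vep}$ such ideals. Any two of them differ by right multiplication by some $k\in\Gamma$ with $\|k\|\ll|\ell|^{O(1)}$.

\medskip\noindent\textbf{(D)} Let $D>0$. Suppose that no $p\mid\dd$ splits in the quadratic field $\Q(\sqrt D)$, and that $\Z[\sqrt D]$ is maximal at these primes. Then there are $\gg D^{1/2-\vep}$ elements $\xi\in\OO$ with
\[
\xi^2=D,\qquad \OO\cap\Q(\xi)=\Z[\xi],\qquad\|\xi\|\ll\sqrt D .
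\]
Indeed, by Eichler's theorem \cite[Chapter 30]{Voight}, the number of classes of optimal embeddings of $\Z[\sqrt D]$ is at least the class number. By the class number formula and Siegel's theorem, the corresponding closed geodesics on $\Gamma\backslash\HH$ have total length $\gg D^{1/2-\vep}$. Hence that many axes meet a fixed compact fundamental domain.

\section{Bound for the diameter}

We begin with a supply of elements of $\Lambda$ of small norm. It will be used for both inequalities of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:supply}
Let $\ell$ be a nonzero square modulo $q$, with $|\ell|\le q$ and $p^2\nmid\ell$ for all $p\mid\dd$. Let $R\ge4\dd q^2$. Then there are $\gg R^{2-2\vep}q^{-3}$ primitive $\delta\in\Lambda$ with $n(\delta)=\ell$ and $\|\delta\|\ll R$.
\end{lemma}

\begin{proof}
Choose a residue class of $a$ modulo $4\dd q^2$ as follows. First require $a^2\equiv\ell\pmod{q^2}$. For odd $p\mid\dd$, require $p\mid a$ if $p\mid \ell$, and otherwise require $a^2-\ell$ to be a nonresidue modulo $p$. The latter is possible because $\sum_{a \bmod p}(\frac{a^2-\ell}{p})=-1$. If $2\mid\dd$, require $a^2-\ell\equiv2$ or $3\pmod4$.

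The class has $\gg R/q^2$ members in $[R,2R]$. For each of them, (D) applies to $D=(a^2-\ell)/q^2\asymp R^2/q^2$. The elements $\delta=a+q\xi$ are distinct and have norm $\ell$. They are primitive because $\OO\cap\Q(\xi)=\Z[\xi]$ and $(a,q)=1$.
\end{proof}

\begin{prop}\label{prop:lower}
We have $\diam S_q\ge4\log q-O(1)$.
\end{prop}

\begin{proof}
Fix a prime $p\nmid\dd$, and take a primitive $\sigma\in\Lambda$ of norm $p^2$ from Lemma \ref{lem:supply}. For $\gamma\in\Lambda^1$ the element $\gamma\sigma$ is primitive, so it is not $\pm p$. By \eqref{eq:disc} its trace is congruent to $\pm2p$ modulo $q^2$, but is not $\pm2p$. Hence $\|\gamma\sigma\|\gg q^2$, and $\cosh d(i,\gamma\sigma i)\gg q^4$ for all $\gamma\in\Lambda^1$.
\end{proof}

For the upper bound, put $X=q^{5+\eta}$. Fix a smooth $\psi\ge0$ supported in $[1,2]$, not identically zero, and define
\[
\CC(z,w)=\sum_{\gamma\in\Lambda^1}\int_0^\infty\psi(Xy)\,e^{-2\pi y\cosh d(z,\gamma w)}\,\frac{dy}y .
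\]
We say that $(z,w)$ is \emph{adjacent} to $(z',w')$ if $d(z,z')\le1$, $d(w,w')\le1$, and there is a subspace $E\subset\OO\otimes\Q$ of dimension $0$ or $1$ such that
\begin{equation}\label{eq:adjacent}
|\alpha|_{z,w}=|\alpha|_{z',w'}\quad(\alpha\in E),\qquad\quad |\alpha|_{z,w}^2\ge q/8\quad(\alpha\in\Lambda\setminus E).
\end{equation}

\begin{prop}\label{prop:chain}
Every pair $(z,w)$ is joined, by a chain of $O(\log q)$ pairs each adjacent to the next, to a pair $(z^*,w^*)$ with $\CC(z^*,w^*)\gge X/q^3$.
\end{prop}

\begin{proof}
Adjacency and $\CC$ are preserved by $(z,w)\mapsto(kz,k\gamma w)$ for $k\in\Gamma$ and $\gamma\in\Lambda^1$. By (C) we may therefore assume that $d(z,i)\ll1$ and $d(z,w)\ll\log q$.

Move $w$ towards $z$ in steps of length at most $1$. Stop at the first pair for which some nonzero $\sigma\in\Lambda$ has $|\sigma|^2\le q$. This happens at the latest when $w=z$, with $\sigma=1$. Every earlier pair is adjacent to the next with $E=0$. So we may assume that such a $\sigma$ exists for $(z,w)$.

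Since $\sigma\notin q\OO$, we may take $\sigma$ primitive, and $\ell=n(\sigma)$ is a nonzero square modulo $q$. Put $r=d(z,\sigma w)$, so that $|\ell|\cosh r\le q$.

\emph{The end of the chain.} Apply Lemma \ref{lem:supply} with $R^2=|\ell|Xe^r$. It gives $\gge|\ell|Xe^rq^{-3}$ primitive $\delta\in\Lambda$ of norm $\ell$ with
\[
d(i,\delta i)\le\log X+r+O(1).
\]
By (C) there is $k\in\Gamma$, with $\|k\|\ll q^{O(1)}$, such that $\OO\delta=\OO\bar\sigma k$ for $\gge Xe^rq^{-3}$ of them. For these, $k\delta k^{-1}=\gamma\bar\sigma$ with $\gamma\in\Gamma$. Both $k\delta k^{-1}$ and $\bar\sigma$ are nonzero scalars modulo $q$, so $\gamma\in\Lambda^1$.

Put $w^*=\bar\sigma ki$. Then $\sigma w^*=ki$ and $d(ki,\gamma w^*)=d(i,\delta i)$. Since $r\le\log X$, the disc of radius $\log X+r+O(1)$ about $ki$ is covered by $O(e^r)$ discs of radius $\log X+O(1)$ whose centres are at distance $r$ from $ki$. One of these centres $z^*$ satisfies
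\[
\CC(z^*,w^*)\gge X/q^3,\qquad d(z^*,\sigma w^*)=r .
\]

\emph{The chain.} The pairs $(z',w')$ with $d(z',\sigma w')=r$ are given by
\[
z'=g(ie^{r/2}),\qquad \sigma w'=g(ie^{-r/2}),\qquad g\in\SL_2(\R).
\]
All of them give $\sigma$ the same length. By \eqref{eq:repel}, any two of them satisfy \eqref{eq:adjacent} with $E=\Q\sigma$. We thus pass to an adjacent pair when we multiply $g$ on the right by $\diag(e^{s/2},e^{-s/2})$ with $|s|\le1$, or by an upper or lower triangular unipotent matrix whose off-diagonal entry has size at most $e^{-r/2}$.

By conjugating with diagonal matrices, we can write a triangular unipotent matrix of size $q^{O(1)}$ as a product of $O(\log q)$ such steps. The pairs $(z,w)$ and $(z^*,w^*)$ correspond to matrices $g$ and $g^*$ of size $q^{O(1)}$. Finally, $g^{-1}g^*$ is a product of four triangular unipotent matrices of size $q^{O(1)}$.
\end{proof}

It remains to show that $\CC$ changes little between adjacent pairs. From now on we fix $(z,w)$ adjacent to $(z',w')$, with its subspace $E$, and we write $|\cdot|=|\cdot|_{z,w}$.

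\subsection{The Theta Kernel}

Put $N=\dd q^2$. For $\tau=x+iy\in\HH$ let
\[
f_\alpha(\tau)=y\,e(n(\alpha)x)\,e^{-2\pi y|\alpha|^2},\qquad\Theta(\tau)=\sum_{\alpha\in\Lambda}f_\alpha(\tau).
\]
Define $f'_\alpha$ and $\Theta'$ in the same way from $(z',w')$, and put $F=\Theta-\Theta'$. For a function $H$ on $\HH$ and $g\in\SL_2(\Z)$, write $H_g(\tau)=H(g(N\tau)/N)$. Let $\Gamma^0(N)$ be the transpose of $\Gamma_0(N)$. Sums over $g$ run over representatives of $\Gamma^0(N)\backslash\SL_2(\Z)$.

\begin{lemma}\label{lem:cusps}
The function $\Theta$ is $\Gamma_0(N)$-invariant. We have $\Theta_g=\sum_{\alpha\in\Lambda}c_g(\alpha)f_\alpha$, where the $c_g(\alpha)$ do not depend on $(z,w)$ and
\[
\sum_g\max_\alpha|c_g(\alpha)|^2\ll N .
\]
\end{lemma}

\begin{proof}
We use the transformation law of Siegel theta functions \cite[Theorem 4.1]{Borcherds}. In signature $(2,2)$ it says that the theta functions of the cosets of an even lattice in its dual, with the factor $y$ included, form a vector of weight $0$ for the Weil representation $\varrho$.

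The even lattice $(\OO,n)$ has level $\dd$ and determinant $\dd^2$. At $q$ we have $\Lambda_q=\Z_q\perp q\OO_q^0$, where $\OO_q^0$ is the trace zero part. Thus $(\Lambda,n)$ has level $N$ and square determinant $\dd^2q^6$. This gives the invariance.

Next consider the even lattice $(N\Lambda^\sharp,n/N)$. Its dual is $\Lambda$. Its discriminant group $\DD=\Lambda/N\Lambda^\sharp$ has order $\dd^2q^2$ and cyclic $q$-part. Its theta vector is proportional to the vector with components $\sum_{\alpha\in\nu}f_\alpha(\tau/N)$, $\nu\in\DD$, and these components add up to $\Theta(\tau/N)$.

Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The row $(1,\dots,1)$ is $|\DD|^{1/2}$ times the zeroth row of $\varrho(S)$. So $c_g(\alpha)$ is $|\DD|^{1/2}$ times an entry of $\varrho(Sg)$. If $g$ has top row $(a,b)$, then $Sg$ has lower left entry $a$. By \cite[Theorem 4.7]{Scheithauer}, the entries of $\varrho(Sg)$ have modulus $0$ or $|a\DD|^{-1/2}$. Hence $|c_g(\alpha)|^2\ll(a,q^2)$.

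The cosets correspond to the points $(a:b)\in\mathbb P^1(\Z/N\Z)$. For $i=0,1,2$, there are $O(q^{2-i})$ of them with $(a,q^2)=q^i$.
\end{proof}

By \eqref{eq:adjacent} the terms with $\alpha\in E$ cancel in $F$:
\begin{equation}\label{eq:Fg}
F_g=\sum_{\alpha\in\Lambda\setminus E}c_g(\alpha)(f_\alpha-f'_\alpha).
\end{equation}
In particular $F$ decays exponentially at every cusp.

We shall integrate a function that is not positive, so we need an exact unfolding identity. The following one is of the kind used in \cite{Nelson}, and is related to the delta symbol of \cite{DFI}.

\begin{lemma}\label{lem:unfold}
There is a fixed function $\omega(y)\ll e^{-1/y}$ such that, for every bounded $\Gamma_0(N)$-invariant function $H$,
\[
\int_{\Gamma_0(N)\backslash\HH}H\,d\mu=\frac1N\sum_g\int_0^\infty\!\!\int_0^1H_g(\tau)\,\omega(Ny)\,d\mu(\tau).
\]
\end{lemma}

\begin{proof}
Let $\phi(s)=(2\pi s-1)e^{-\pi s}$. The function $\phi(|v|^2)$ on $\R^2$ is the negative of its own Fourier transform. By Poisson summation, its sum over any unimodular lattice vanishes. Since $\phi(0)=-1$,
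\[
1=\sum_{(c,d)\ne(0,0)}\phi\Big(\frac{|c\tau+d|^2}{y}\Big)=\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}\omega(\operatorname{Im}\gamma\tau),
\]
where $\Gamma_\infty$ is the stabilizer of $\infty$ and $\omega(y)=2\sum_{m\ge1}\phi(m^2/y)$. The bound for $\omega$ is clear for $y\le1$. For $y\ge1$ it follows from $\int_\R\phi(s^2)\,ds=0$.

The integral of $H$ equals the integral of $\sum_gH(g\tau/N)$ over $\SL_2(\Z)\backslash\HH$. Insert the identity above and unfold. Then replace $\int_0^1dx$ by $N^{-1}\int_0^Ndx$, and substitute $N\tau$ for $\tau$.
\end{proof}

\subsection{Amplification}

Inner products are taken in $L^2(\Gamma_0(N)\backslash\HH,d\mu)$. Let $\varphi_j$ be an orthonormal basis of Maass cusp forms, with eigenvalues $\frac14+t_j^2$ and first Fourier terms $\rho_j\sqrt yK_{it_j}(2\pi y)e(x)$. Put $b_j=\langle F,\varphi_j\rangle$. The only residual eigenfunction is the constant. The exceptional forms have $t_j=i\theta_j$ with $0<\theta_j\le\frac14$, by Selberg's theorem \cite{Selberg}.

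\begin{lemma}\label{lem:spectral}
We have
\[
|\CC(z,w)-\CC(z',w')|^2\lle Xq^{\eta/2}\Big(\|F\|^2+\sum_{\mathrm{exc}}q^{2\theta_j}|b_j|^2\Big).
\]
\end{lemma}

\begin{proof}
Consider the Poincar\'e series
\[
P_Z(\tau)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(N)}\psi(Z\operatorname{Im}\gamma\tau)\,e(\operatorname{Re}\gamma\tau).
\]
Unfolding gives $\langle F,P_X\rangle=\CC(z,w)-\CC(z',w')$. It also gives $\langle1,P_Z\rangle=0$ and $\langle\varphi_j,P_Z\rangle=\rho_jI_Z(t_j)$, where
\[
I_Z(t)=\int_0^\infty\psi(Zy)\,y^{-3/2}K_{it}(2\pi y)\,dy .
\]
We apply Parseval's formula to $\langle F,P_X\rangle$.

For real $t$ and $0<s\le1$ we have $K_{it}(s)\ll e^{-\pi|t|/2}\log(2/s)$. Using Bessel's equation and integrating by parts twice,
\[
I_X(t)\ll X^{1/2}(\log X)\,e^{-\pi|t|/2}(1+|t|)^{-2}.
\]
The spectral large sieve \cite[Theorem 2]{DI} gives $\sum_{|t_j|\le T}|\rho_j|^2/\cosh\pi t_j\ll T^2$ for $T\ge1$, uniformly in $N$, and the same bound for the continuous spectrum. By Cauchy--Schwarz, the tempered spectrum contributes $\lle X^{1/2}\|F\|$.

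For $0<\theta\le\frac14$ and large $Z$, the formula $K_\theta(s)=\int_0^\infty e^{-s\cosh v}\cosh(\theta v)\,dv$ gives
\[
Z^{1/2+\theta}\ll I_Z(i\theta)\ll Z^{1/2+\theta}\log Z .
\]
We recall the density estimate of Iwaniec \cite{Iwaniec}. Unfolding gives
\[
\|P_Z\|^2\ll Z\Big(1+\sum_{N\mid c,\ 0<c\ll Z}\frac{|S(1,1;c)|}{c}\Big).
\]
For $Z=N^2$ this is $\lle Z$, by Weil's bound for Kloosterman sums. Bessel's inequality then yields
\[
\sum_{\mathrm{exc}}N^{4\theta_j}|\rho_j|^2\lle1 .
\]
Since $X^{\theta_j}\le q^{\eta/4}q^{\theta_j}N^{2\theta_j}$, Cauchy--Schwarz shows that the exceptional spectrum contributes $\lle X^{1/2}q^{\eta/4}(\sum_{\mathrm{exc}} q^{2\theta_j}|b_j|^2)^{1/2}$.
\end{proof}

We now produce the weights $q^{2\theta_j}$ geometrically. Let
\[
\NN(V,W)=\#\{(\alpha,\beta)\in(\Lambda\setminus E)^2:\ n(\alpha)=n(\beta),\ |\alpha|\le V,\ |\beta|\le W\}.
\]
Let $\MM$ be the supremum of $\NN(V,W)/(VW)$ over $1\le V\le q^{1+\vep}$ and $1\le W\le qV$.

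\begin{prop}\label{prop:amplified}
We have $\displaystyle\|F\|^2+\sum_{\mathrm{exc}}q^{2\theta_j}|b_j|^2\lle\MM+q^{-1}$.
\end{prop}

\begin{proof}
Our amplifier is the operator
\[
\Amp H(\tau)=\frac1q\int_{d(\tau,\tau')\le2\log q}H(\tau')\,d\mu(\tau').
\]
It commutes with isometries. For $q^{-2}\le s\le q^2$, the horizontal section of the disc at height $ys$ has Euclidean length $yL(s)$, where
\[
L(s)=2\sqrt{(s-q^{-2})(q^2-s)}\le2q\sqrt s .
\]
So $\Amp$ acts on eigenfunctions with parameter $t$ by the scalar
\[
\hat k(t)=\hat k(-t)=q^{-1}\int L(s)\,s^{-3/2+it}\,ds .
\]
For real $t$ we have $\hat k(t)\ll\log q$. For $0\le\theta\le\frac12$ the integrand is positive, and the range $q^2/4\le s\le q^2/2$ shows that $\hat k(-i\theta)\gg q^{2\theta}$. The spectral expansion of $\langle\Amp F,F\rangle$ therefore gives
\[
\sum_{\mathrm{exc}}q^{2\theta_j}|b_j|^2\ll|\langle\Amp F,F\rangle|+\|F\|^2\log q .
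\]

The function $\Amp f_\beta$ is $e(n(\beta)x)$ times a function of $y$, and
\[
|\Amp f_\beta(\tau)|\le2y\int_{q^{-2}}^\infty s^{-1/2}e^{-2\pi ys|\beta|^2}ds\ll\frac{\sqrt y}{|\beta|}\,e^{-cy|\beta|^2/q^2}
\]
for an absolute $c>0$. The last bound also holds for $f_\beta$. It holds for $f'_\beta$ and $\Amp f'_\beta$ as well, because the two length functions are comparable.

Apply Lemma \ref{lem:unfold} to $\bar F\,\Amp F$ and to $|F|^2$, and insert \eqref{eq:Fg}. The integral over $x$ forces $n(\alpha)=n(\beta)$, and Lemma \ref{lem:cusps} bounds the sum over $g$. So $|\langle\Amp F,F\rangle|+\|F\|^2$ is
\[
\ll\int_0^\infty e^{-1/(Ny)}\sum_{\substack{\alpha,\beta\in\Lambda\setminus E\\n(\alpha)=n(\beta)}}\frac{e^{-cy|\alpha|^2-cy|\beta|^2/q^2}}{|\beta|}\,\frac{dy}{\sqrt y}.
\]
The range $y<q^{-2-\vep}$ contributes less than any power of $q^{-1}$. So does the range $y>1$, because $|\alpha|^2\ge q/8$. For the remaining $y$, put $V=q^{\vep/2}y^{-1/2}$. The terms with $|\alpha|>V$ or $|\beta|>qV$ are negligible in the same sense. Splitting $|\beta|$ into dyadic ranges bounds the rest of the sum by $O(\MM V\log q)$. The integral is then $\lle\MM$.
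\end{proof}

\subsection{Counting Quaternions}

We must show that $\MM\lle1/q$. First,
\begin{equation}\label{eq:ball}
\#\{\alpha\in\Lambda\setminus E:|\alpha|\le V\}\lle V^2/q\lle V\qquad(V\ll q^{1+\vep}).
\end{equation}
To see this, note that the minima of $\Lambda$ satisfy $\lambda_1\lambda_2\gg q$ by \eqref{eq:repel}, and $\prod\lambda_i\asymp q^3$. Also $\lambda_4\ll q$, since $q\OO\subset\Lambda$. If $V\ge\lambda_2$, then (A) gives the bound $O(V^2/q+V^3/q^2+V^4/q^3)$. If $V<\lambda_2$, the vectors counted are multiples of a single vector of length $\gg\sqrt q$.

For $1\le M\le U^2\le q^4$, put
\[
\Omega=\{u\in\OO:\ 0<|u|\le U,\ |n(u)|\le M\}.
\]
This is the set of lattice points in a thin neighbourhood of a cone. The next lemma counts them in a hyperplane. Its use of the repulsion between planes of small covolume is familiar from \cite{EMM}.

\begin{lemma}\label{lem:cone}
If $\alpha\in\OO$ is primitive and $|\alpha|\le q^2$, then
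\[
\#(\Omega\cap\alpha^\perp)\lle U+M+UM/|\alpha| .
\]
\end{lemma}

\begin{proof}
\emph{Coordinates.} Since $\dd\,\OO^\sharp\subset\OO$ and $\alpha$ is primitive, $\langle\alpha,\OO\rangle$ contains $\dd\Z$. So $\OO\cap\alpha^\perp$ has covolume $\asymp|\alpha|$.

Choose $g_z,g_w$ so that $g_z^{-1}\alpha g_w=\diag(s_1,s_2)$ with $s_1\ge|s_2|>0$. Write $g_z^{-1}ug_w=(u_{ij})$. On $\alpha^\perp$ we have $u_{22}=-(s_2/s_1)u_{11}$. Take as coordinates
\[
x_1=u_{12},\qquad x_2=\pm u_{21},\qquad x_3=|s_2/s_1|^{1/2}u_{11},
\]
with the sign chosen so that $n=\pm Q$, where $Q=x_1x_2-x_3^2$. Then $\OO\cap\alpha^\perp$ becomes a lattice $\mathcal L\subset\R^3$ of covolume $\Delta\asymp|s_2/s_1|^{1/2}|\alpha|$. Its nonzero points have $|Q|\ge1$, so $\Delta\gg1$. The points to be counted satisfy
\[
x_1,x_2\ll U,\qquad|x_3|\le T:=2|s_2/s_1|^{1/2}U,\qquad|Q|\le M .
\]
We have $T\ll U$ and $T/\Delta\asymp U/|\alpha|$. Also $T\sqrt{M/\Delta}\le T+TM/\Delta$. It therefore suffices to prove the bound
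\begin{equation}\label{eq:target}
\lle M+T+T\sqrt{M/\Delta}+TM/\Delta .
\end{equation}

\emph{Boxes.} By symmetry assume $|x_2|\le|x_1|$. We may fix $Y=2^i\sqrt M\ll U$, and assume that $Y/2<|x_1|\le Y$ if $i\ge1$, or that $|x_1|\le\sqrt M$ if $i=0$. The maps
\[
G_{s,h}(x)=\big(hx_1,\ h^{-1}(x_2-2sx_3+s^2x_1),\ x_3-sx_1\big)
\]
preserve $Q$ and volume. Put $h=\sqrt M/Y$. Given a point, let $s$ be a multiple of $h$ nearest to $x_3/x_1$, or $s=0$ if $i=0$. The condition $|Q|\le M$ then shows that the point lies in the box
\[
B_s=\{x:\ |x_3|\le T,\ \|G_{s,h}x\|_\infty\le4\sqrt M\}.
\]
Here $|s|\le4T/Y$. So the $s$ lie in an interval of length $J=h+8T/Y$, and the number of boxes is $\ll J/h\ll1+T/\sqrt M$. Their total volume is $\ll TM$, since only $s=0$ occurs when $4T<\sqrt M$.

By (A), the boxes whose lattice points span $\R^3$ contribute $\ll TM/\Delta$. A box whose lattice points span a line contains $\ll\sqrt M$ of them, since $Q\ll M$ on the box. Such boxes contribute $\ll\sqrt M+T$. There remain the boxes whose lattice points span a plane.

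\emph{Planes.} For a lattice plane $\Pi$ with basis $e_1,e_2$ of $\mathcal L\cap\Pi$, write
\[
\det(e_1,e_2,x)=a_0x_1+a_2x_2+a_1x_3,\qquad p(s)=a_2s^2+a_1s+a_0 .
\]
Composing this linear form with $G_{s,h}^{-1}$ shows that the covolume of $G_{s,h}(\mathcal L\cap\Pi)$ is comparable to
\[
\|\Pi\|_{s,h}=\max\big(|p(s)|/h,\ |p'(s)|,\ |a_2|h\big).
\]
This is $\gg1$, because nonzero lattice points have $|Q|\ge 1$. The cross product of the normal vectors $e_1\times e_2$ of two distinct planes is a nonzero element of $\Delta\mathcal L$. Applying this in the transformed lattice gives
\begin{equation}\label{eq:planes}
\|\Pi\|_{s,h'}\|\Pi'\|_{s,h'}\gg\Delta\qquad(\Pi\ne\Pi',\ s\in\R,\ h'>0).
\end{equation}

A box $B_s$ with plane $\Pi$ contains $\ll M/\|\Pi\|_{s,h}$ points. Let $c_0$ be a small constant. The boxes with $\|\Pi\|_{s,h}>c_0\sqrt\Delta$ contribute
\begin{equation}\label{eq:planar}
\ll\frac{JM}{h\sqrt\Delta}\ll M+T\sqrt{M/\Delta}.
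\end{equation}

Sort the other boxes into $O(\log^2q)$ classes. A class is defined by a dyadic $K\le c_0\sqrt\Delta$ with $K/2<\|\Pi\|_{s,h}\le K$, and by the least $m\ge0$ such that
\[
|a_2|\le A:=2^mc_0\sqrt\Delta/J .
\]
Put $h'=J/2^m$, so that $Ah'=c_0\sqrt\Delta$. If $m=0$ then $h'\ge h$. If $m\ge1$ then $Ah\le 2|a_2|h\le2K$, so $h'\ge h/2$.

Suppose that $B_s$ and $B_{s'}$ are in the same class and $|s-s'|\le h'$. By Taylor's formula, both of their planes satisfy
\[
\|\cdot\|_{s,h'}\ll K+Ah'\ll c_0\sqrt\Delta .
\]
For small $c_0$, \eqref{eq:planes} forces the planes to coincide. So a class involves only $O(2^m)$ planes.

If $m=0$, each of these $O(1)$ planes contains $\lle M$ points of $\Omega$, by (B). Now let $m\ge1$. The set where $|p(s)|\le Kh$ consists of at most two intervals, of length $\ll\sqrt{Kh/A}$. So each plane belongs to $\ll\sqrt{K/(hA)}$ boxes of the class. The class contributes
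\[
\ll\frac{JA}{\sqrt\Delta}\cdot\sqrt{\frac K{hA}}\cdot\frac MK=\frac{JM}{h\sqrt\Delta}\sqrt{\frac{Ah}K}.
\]
This is bounded as in \eqref{eq:planar}, and \eqref{eq:target} follows.
\end{proof}

\begin{prop}\label{prop:count}
For $1\le V\le q^{1+\vep}$ and $1\le W\le qV$ we have $\NN(V,W)\lle VW/q$.
\end{prop}

\begin{proof}
Elements of $\Lambda$ are scalars modulo $q\OO$. So $n(\alpha)=n(\beta)$ implies $\beta\equiv\pm\alpha\pmod{q\OO}$. If $W\le q^{1+\vep}$, each of $\alpha,\beta$ leaves $\lle1$ choices for the other, and \eqref{eq:ball} gives $\NN\lle\min(V,W)^2/q$.

Suppose that $W>q^{1+\vep}$, and write $\pm\beta=\alpha+qu$ with $u\in\OO$. The case $u=0$ contributes $\lle V^2/q$. For $u\ne0$ we must count the solutions of
\begin{equation}\label{eq:linear}
\langle\alpha,u\rangle=-q\,n(u).
\end{equation}
Here $u\in\Omega$, with
\[
U=2W/q\le2V,\qquad M=2UV/q\le U^2 .
\]
There are no solutions unless $M\ge1$. Note that $M\lle U\lle q$. Our goal is the bound $\lle UV$.

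We first remove two degenerate cases. There are $\lle1$ elements $\alpha\in q\OO$. For each of them, the possible $u$ lie on $O(U^2)$ rational affine planes, so (B) gives $\lle U^2$ solutions. Next suppose that $E$ is a line and $u\perp E$. By (A) these $u$ lie on $O(U)$ rational affine planes. So (B) gives $\lle U$ solutions for each $\alpha$, and \eqref{eq:ball} gives $\lle UV$ in total.

In the remaining cases $\alpha\notin q\OO$, so \eqref{eq:linear} puts $u$ in the lattice
\[
\Lambda'=\{u\in\OO:\tr u\equiv0\pmod q\}.
\]
It has index $q$ in $\OO$. It satisfies $\langle\Lambda,\Lambda'\rangle\subset q\Z$ and $\Lambda'^{\sharp}=\OO^\sharp+q^{-1}\Z\subset(\dd q)^{-1}\Lambda$.

Let $\nu(u)$ be the number of nonzero $\alpha_0\in\Lambda$ with $\alpha_0\perp u$ and $|\alpha_0|\le C_0V$, where $C_0$ is a large constant. Because of the case just removed, these $\alpha_0$ are not in $E$. Equation \eqref{eq:linear} is linear in $\alpha$, so a given $u$ occurs in at most $1+\nu(u)$ solutions.

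\emph{The $u$ with $\nu(u)=0$.} Let $z_j$ run over a $1$-net of the disc of radius $r=\log(U^2/M)$ about $z$. There are $\ll U^2/M$ such points. Write $|\cdot|_j=|\cdot|_{z_j,w}$, so that $|\cdot|\ll(U/\sqrt M)|\cdot|_j$. For $u\in\Omega$, some $j$ satisfies $d(z_j,uw)\le1+\max(0,d(z,uw)-r)$. For this $j$,
\[
|u|_j^2\ll|n(u)|+e^{-r}|u|^2\ll M .
\]
So $\Omega$ is covered by the ellipsoids $|u|_j\le C_1\sqrt M$, for a constant $C_1$. Put
\[
\kappa=\min\Big(\sqrt M,\ \frac q{2C_1\sqrt M}\Big)\gge\sqrt M .
\]

Suppose that some nonzero $\alpha_0\in\Lambda$ has $|\alpha_0|_j<\kappa$. Then $|\alpha_0|\ll U\ll V$. For every $u\in\Lambda'$ in the $j$th ellipsoid we have $|\langle\alpha_0,u\rangle|<q$, and hence $\langle\alpha_0,u\rangle=0$. So $\nu(u)\ge1$ for all these $u$.

Suppose that there is no such $\alpha_0$. By (A), the minima $m_i$ of $\Lambda'$ for $|\cdot|_j$ then satisfy $m_4\ll q/\kappa$, in addition to $m_1\ge1$ and $\prod m_i\asymp q$. The number of points of $\Lambda'$ in the ellipsoid is therefore
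\[
\ll M+M^{3/2}/\kappa+M^2/q\lle M .
\]
Summing over $j$, there are $\lle U^2\ll UV$ elements $u$ with $\nu(u)=0$.

\emph{The $u$ with $\nu(u)\ge1$.} They contribute at most $2\sum_u\nu(u)$. Interchange the order of summation, and write $\alpha_0=k\alpha_1$ with $k\ge1$ and $\alpha_1$ primitive. By Lemma \ref{lem:cone}, the sum is
\[
\lle\sum_{\substack{\alpha_0\in\Lambda\setminus E\\|\alpha_0|\le C_0V}}\Big(U+\frac{UM}{|\alpha_1|}\Big).
\]
The first term gives $\lle UV$, by \eqref{eq:ball}. There are $\lle1$ elements $\alpha_0\in q\OO$, and for all the others $\alpha_1\in\Lambda\setminus E$. So \eqref{eq:ball} also gives
\[
\sum_{\alpha_0}\frac1{|\alpha_1|}\lle1+V\sum_{\substack{\alpha_1\in\Lambda\setminus E\\|\alpha_1|\le C_0V}}\frac1{|\alpha_1|^2}\lle1+\frac Vq\lle1 .
\]
The second term therefore gives $\lle UM\lle UV$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is Proposition \ref{prop:lower}. By Lemma \ref{lem:spectral} and Propositions \ref{prop:amplified} and \ref{prop:count}, adjacent pairs satisfy
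\[
|\CC(z,w)-\CC(z',w')|\lle X^{1/2}q^{\eta/4-1/2}=q^{2+3\eta/4}.
\]
By Proposition \ref{prop:chain}, every pair is $O(\log q)$ steps away from one with $\CC\gge q^{2+\eta}$. Take $\vep$ small in terms of $\eta$. Then for large $q$ we have $\CC(z,w)\ge1$ for all $z,w\in\HH$.

There are $O(R^2)$ elements $\gamma\in\Lambda^1$ with $\cosh d(z,\gamma w)\le R$. So the terms of $\CC(z,w)$ with $\cosh d(z,\gamma w)>Xq^\eta$ contribute $o(1)$. Hence some $\gamma\in\pm\Gamma(q)$ has $\cosh d(z,\gamma w)\le q^{5+2\eta}$. As $\eta$ is arbitrary, this proves the upper bound.

Finally, let $\gamma_0\in\Gamma$ be any lift of a given element of $\SL_2(\Z/q\Z)$. Taking $z=i$ and $w=\gamma_0i$, we find $\gamma\in\Gamma(q)$ with
\[
\|\gamma\gamma_0\|^2=2\cosh d(i,\gamma\gamma_0i)\ll q^{5+2\eta}.\qedhere
\]
\end{proof}

\end{document}
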